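\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\DeclareMathOperator{\diam}{diam}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Stochastic stability of attractors with one unstable direction under impulsive type forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We deduce the stochastic stability of a smooth attractor with one unstable direction from three properties of the unperturbed dynamics: the SRB measure has exponential tails, small errors can grow to a fixed size in logarithmic time, and the attractor is locally eventually onto. The stationary measures then converge to the SRB measure at a H\"older rate in the noise intensity. No invariant foliation, dominated splitting, small Jacobian or control of critical orbits is assumed, and no hypothesis is made on the random orbits. The noise has an even log-concave law and may act through a single parameter. The result applies to flows with folding Poincar\'e maps under the impulsive forcing of Gianfelice and Vaienti. It also shows that exponential mixing implies stochastic stability for multimodal interval maps, and it gives a rate of stochastic stability for H\'enon attractors.
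\end{abstract}

\tableofcontents

\begin{description}
\item[AMS subject classification:] {\small 37H30, 37C40, 37D45, 34F05.}
\item[Keywords and phrases:] {\small Random perturbations of dynamical systems, zero-noise limit, SRB measure, H\'enon attractor, piecewise deterministic Markov processes.}
\end{description}

\part{Introduction, notations and results}

\section{Attractors with one unstable direction}

Many low-dimensional models of the atmosphere contract volumes and stretch a single direction. At its classical parameters the Lorenz'63 model does so in an orderly way. Its attractor is singular hyperbolic \cite{Tu}, its Poincar\'e map preserves a contracting foliation, and both features survive small changes of the equations.

In other models the stretched direction is also folded. The H\'enon map \cite{He} was devised to imitate this behaviour, and similar attractors are seen numerically in the seasonally forced Lorenz'84 model \cite{BSV}. Folding creates tangencies between stable and unstable directions. Such an attractor may still carry an SRB measure with exponential decay of correlations \cite{BC}, \cite{BY2}, \cite{Yo}, \cite{WY}.

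\subsection{Stability of the invariant measure}

\subsubsection{Statistical stability}

The SRB measure of a geometric Lorenz flow varies continuously with the vector field \cite{AS}. Attractors with folds are much more fragile: H\'enon attractors are approximated by maps with periodic sinks \cite{Ur}. An argument for their stability under noise therefore cannot rely on the individual perturbed maps being chaotic.

\subsubsection{Random perturbations}

An SRB measure is stochastically stable if it is the limit of the stationary measures as the noise vanishes. That this should be the rule is part of Palis' program \cite{Pa}. The known results are of three kinds.

The first kind uses a hyperbolic structure shared by all nearby systems. It covers hyperbolic and geometric Lorenz attractors \cite{Ki}, sectional-Anosov flows \cite{MM}, and the classical Lorenz flow under impulsive forcing \cite{GV}.

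The second kind allows folds or critical points, and proceeds by comparing random orbits with critical orbits along which the derivative grows. For interval maps see \cite{BY1}, \cite{BaV} and Shen's theorem \cite{Sh}, which assumes $\sum_n|Df^n(v)|^{-1}<\infty$ at every critical value $v$. For contracting Lorenz maps see \cite{Me}, \cite{Ji}. The result closest to ours is the theorem of Benedicks and Viana \cite{BV2} on H\'enon-like attractors, whose proof rests on the Benedicks--Carleson construction.

The third kind consists of general criteria \cite{AA}, \cite{AAV}, \cite{CY}. Their hypotheses concern the expansion, or the Lyapunov exponents, of the \emph{random} system. In the presence of folds, checking them is the main difficulty.

Here we prove a general theorem whose dynamical hypotheses involve only the unperturbed map.

\section{Physical motivation}

Gianfelice and Vaienti \cite{GV} model a slowly varying forcing, such as the anthropogenic one, by drawing a new vector field each time the trajectory crosses a Poincar\'e section. The long-time statistics is then governed by a random composition of return maps. For the classical Lorenz flow they reduce this composition to one dimension along the stable foliation.

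A model that folds offers no such reduction, and one seldom knows its critical orbits. One would like to infer that its statistics withstands a weak random forcing from the fact that the unforced model is strongly chaotic.

\subsection{Modeling random perturbations of impulsive type}

Let $\mathcal M=\mathbb R^{d_1}\times\mathbb T^{d_2}$, $d=d_1+d_2$, and let $U\subset\mathcal M$ be compact. Let $(x,\eta)\mapsto R_\eta(x)\in\mathcal M$ be of class $C^\infty$ near $U\times\{0\}\subset\mathcal M\times\mathbb R^k$. We put $R:=R_0$, suppose that $R(U)\subset\operatorname{int}U$, and consider the attractor $\Lambda:=\bigcap_{n\ge0}R^n(U)$. The map $R$ need not be invertible. The perturbed evolution is the Markov chain
\begin{equation}\label{chain}
X_n=R_{\eps\xi_n}(X_{n-1}),\qquad X_0\in U .
\end{equation}
We make two assumptions on the noise.

\begin{description}
\item[N1] The $\xi_n\in\mathbb R^k$ are i.i.d.\ with an even log-concave density.
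\item[N2] There is $l\ge1$ such that, for every $x\in U$, the map $(\eta_1,\dots,\eta_l)\mapsto R_{\eta_l}\circ\dots\circ R_{\eta_1}(x)$ is a submersion at $0$.
\end{description}

Uniform laws on centred balls or cubes and centred Gaussian laws satisfy N1. If the law is unbounded, we let $R_\eta:U\to U$ be defined in any jointly measurable way for $\eta$ outside a neighbourhood of $0$. Additive noise satisfies N2 with $l=1$, and N2 also allows $k=1$.

The remaining assumptions concern $R$ alone. A \emph{continuum} is a compact connected set with more than one point. An \emph{$r$-pseudo-orbit} is a sequence in $U$ with $|y_{n+1}-R(y_n)|\le r$.

\begin{description}
\item[A1] \textbf{Exponential tails.} $\Lambda$ carries an ergodic SRB measure $\nu_0$ with one positive Lyapunov exponent, the others being negative. Let $E^u_n\oplus E^s_n$ be the Oseledets splitting along a typical two-sided orbit. For $\chi>0$, let $\ell\ge1$ be the least number which bounds the norms of the two projections at time $0$ and satisfies
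\[
\|DR^j|E^s_0\|\le\ell e^{-2\chi j},\qquad \|DR^j|E^u_{-j}\|\ge\ell^{-1}e^{2\chi j}\qquad(j\ge0).
\]
We require that $\ell^\alpha$ be integrable for some $\alpha>0$ and $\chi\in(0,1]$. We also require that $\operatorname{Var}_{\nu_0}(\sum_{j<n}\varphi\circ R^j)\le Cn\|\varphi\|_{\Lip}^2$ for Lipschitz $\varphi$.

\item[A2] \textbf{Sensitivity in logarithmic time.} There are $\delta_0,K>0$ such that, for all small $r$ and all $x\in U$, there exist two $r$-pseudo-orbits starting at $x$ which are at least $\delta_0$ apart at some time $n\le K\log(1/r)$.

\item[A3] \textbf{The attractor is locally eventually onto.} If $J\subset\Lambda$ is a continuum and $x\in\Lambda$, some subsequence of $(R^n(J))_{n\ge0}$ converges in the Hausdorff metric to a continuum containing $x$.
\end{description}

In A1, SRB means that the conditional measures on unstable curves are absolutely continuous; for $d=1$ it means that $\nu_0$ has a density. Assumption A1 is what a Young tower with exponential tails provides (Lemma \ref{tower}).

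Assumption A2 holds if smooth densities converge exponentially to equilibrium, that is, if
\[
\Big|\int_U(\varphi\circ R^n)\,\psi\,dx-\nu_0(\varphi)\int_U\psi\,dx\Big|\le Ce^{-cn}\|\varphi\|_{\Lip}\|\psi\|_{\Lip}.
\]
Indeed, take for $\psi$ a bump function on $B(R(x),r)$. The image of this ball after $O(\log(1/r))$ steps then meets two fixed disjoint closed balls centred on the support of $\nu_0$.

Assumption A3 holds for topologically exact interval maps. In higher dimension it forbids, for instance, an arc of a stable manifold to lie inside $\Lambda$. We prove

\begin{theorem}\label{main}
Assume N1, N2 and A1--A3. There are $c_*,C>0$ such that, for all small $\eps$, every stationary probability measure $\nu_\eps$ of \eqref{chain} satisfies
\begin{equation}\label{rate}
|\nu_\eps(\varphi)-\nu_0(\varphi)|\le C\eps^{c_*}\|\varphi\|_{\Lip}
\end{equation}
for all Lipschitz $\varphi$. The exponent $c_*$ depends only on $d$ and $\alpha$.
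\end{theorem}

The corresponding statement for impulsively forced flows is Theorem \ref{flow}. In the appendix we obtain the following two applications.

\begin{corollary}\label{oneD}
Let $U$ be an interval and $\Lambda=R^j(U)$ for some $j$. Suppose that $R|_\Lambda$ is topologically exact and has non-flat critical points. If it has an exponentially mixing absolutely continuous invariant probability measure $\nu_0$, then \eqref{rate} holds for every noise satisfying N1 and N2.
\end{corollary}

These are the Topological Collet--Eckmann maps. When there are several critical points they need not satisfy the summability condition of \cite{Sh}.

\begin{corollary}\label{henon}
Let $R(x,y)=(1-ax^2+y,bx)$, with $(a,b)$ in the positive measure set of parameters with a strange attractor described in Section \ref{Hsec}. Then \eqref{rate} holds for every noise satisfying N1 and N2. This includes additive noise and noise acting on the parameter $a$ alone.
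\end{corollary}

As far as we know, no rate of convergence was available for H\'enon attractors.

\begin{remark}
Theorem \ref{main} does not cover singular return maps, and hence does not cover attractors containing an equilibrium, such as that of \cite{GV}. It gives no convergence of densities in $L^1$, and the papers \cite{Sh}, \cite{BV2} allow noise laws which do not satisfy N1.
\end{remark}

\section{Structure of the paper and results}

The obstacle to stochastic stability is that the noise might hold the chain for a long time in a region which deterministic orbits leave quickly. We do not try to locate such regions. We show that, wherever the chain is, it has probability at least $\eps^\beta$ of starting a long stretch with the right statistics. Here $\beta>0$ is arbitrarily small, while the stretch lasts $\eps^{-\sigma}$ with $\sigma>0$ fixed. The second part of the paper carries this out in five steps.

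\begin{itemize}
\item[\textbf{Step 1}] As long as a smooth curve of trajectories keeps a small diameter, its derivative grows at an arbitrarily small exponential rate. This is an elementary relative of Yomdin's estimates \cite{Ym}, which were applied to zero-noise limits in \cite{CY} and to SRB measures in \cite{Bu}.

\item[\textbf{Step 2}] Over $O(\log(1/\eps))$ steps, we freeze the noise outside a subspace of \emph{bounded} dimension. The remaining variables suffice to steer the chain along either pseudo-orbit of A2. Together with Step 1, this shows that a fraction $\eps^\beta$ of the probability is spread along curves of fixed diameter.

\item[\textbf{Step 3}] By A3, such a curve soon crosses the stable leaves of a set of typical points of positive length.

\item[\textbf{Step 4}] By A1, a definite part of the curve then shadows typical orbits for a time $\eps^{-\sigma}$. We use Pesin's charts, as in \cite{LY}, and a count in the manner of the volume lemma of \cite{BR}.

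\item[\textbf{Step 5}] Stationarity turns these lower bounds into an upper bound on the frequency of atypical behaviour.
\end{itemize}

The third part treats flows. The fourth verifies the assumptions in the examples.

\section{Notations}

We put $L:=\log(1/\eps)$. The letters $C,c$ denote positive constants independent of $\eps$, which may change from line to line. The norm $\|\varphi\|_{\Lip}$ is the sum of the supremum norm and the Lipschitz constant. We write $\mathbb P_x,\mathbb E_x$ for the law and the expectation of the chain started at $x$.

Paths are parametrized by $[0,1]$ and identified with their images when we speak of diameters or Hausdorff limits. For their derivatives, $\|\cdot\|$ is the supremum norm. Differences of nearby points of $\mathcal M$ are vectors of $\mathbb R^d$. For small $\eta$ we have $R_\eta(U)\subset U$, and we fix $\Theta\ge2$ bounding $\|DR_\eta\|$ near $U$.

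\part{Stochastic stability for impulsive type forcing}

\section{The spreading of the noise}

This section uses only N1, N2 and A2.

\subsection{Curves of small diameter}

\begin{lemma}\label{markov}
For every $\beta>0$ there are $\delta\in(0,\delta_0/2)$ and $C$ with the following property. Let $\eta_i:[0,1]\to\mathbb R^k$ be affine with $\|\eta_i\|\le\delta$, let $\gamma_0$ be a constant path in $U$, and put $\gamma_i(t):=R_{\eta_i(t)}(\gamma_{i-1}(t))$. If $\diam\gamma_i\le\delta$ for all $i<n$, then $\|\gamma_n'\|\le Ce^{\beta n}$.
\end{lemma}

\begin{proof}
Choose an integer $q\ge2$ with $e^{q\beta}\ge2\Theta$. We use the interpolation inequality
\[
\|g^{(j)}\|\le C_q\big(h^{-j}\diam g+h^{q-j}\|g^{(q)}\|\big),\qquad 1\le j\le q,\quad 0<h\le1,
\]
where $C_q\ge1$. We claim that $\|\gamma_i^{(q)}\|\le\delta e^{q\beta i}$ for $i\le n$. This is clear for $i=0$. If it holds for some $i<n$, the choice $h=e^{-\beta i}$ gives
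\begin{equation}\label{interp}
\|\gamma_i^{(j)}\|\le2C_q\delta e^{j\beta i},\qquad1\le j\le q .
\end{equation}
The derivatives of $\eta_{i+1}$ obey the same bounds, and $\eta_{i+1}^{(q)}=0$. By the chain rule, $\gamma_{i+1}^{(q)}$ is the sum of $DR_{\eta_{i+1}}(\gamma_i)\gamma_i^{(q)}$ and of terms containing at least two derivatives of $(\gamma_i,\eta_{i+1})$, whose orders add up to $q$. Hence
\[
\|\gamma_{i+1}^{(q)}\|\le(\Theta+C_q'\delta)\,\delta e^{q\beta i},
\]
with $C_q'$ independent of small $\delta$. Taking $C_q'\delta\le\Theta$ proves the claim. The lemma follows from \eqref{interp} with $i=n-1$, $j=1$, and the chain rule.
\end{proof}

\subsection{Freezing most of the noise}

\begin{lemma}\label{freeze}
Fix $K_1$ and $D$. Let $T\le K_1L$, let $V\subset\mathbb R^{kT}$ be a subspace of dimension at most $D$, and let $B_V$ be its closed unit ball. For small $\eps$ and every Borel function $g\ge0$,
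\[
\mathbb E\,g(\xi_1,\dots,\xi_T)\ge cL^{-3D}\inf_{w\in V^\perp,\ |w|\le L}\ \frac1{|B_V|}\int_{B_V}g(w+L^{-2}z)\,dz .
\]
\end{lemma}

\begin{proof}
The density $p$ of $\xi=(\xi_1,\dots,\xi_T)$ is even and log-concave, so it is largest at $0$. Marginals of log-concave functions are log-concave \cite{Pr}. Thus
\[
\bar p(z):=\int_{w\in V^\perp,\ |w|\le L}p(w+z)\,dw,\qquad z\in V,
\]
is also even and log-concave, and largest at $0$. Since $\mathbb E|\xi|^2=O(L)$, we have $\mathbb P(|\xi|\le L)\ge1/2$. Therefore $\bar p(0)\ge cL^{-D}$.

The density of $\xi_1$ is continuous and positive at $0$, so $p(z/L)\ge2^{-T}p(0)$ for $z\in B_V$ and small $\eps$. By log-concavity,
\[
p\big((1-L^{-1})w+L^{-2}z\big)\ge p(w)^{1-1/L}\,p(z/L)^{1/L}\ge2^{-K_1}p(w).
\]
Use the variables $\xi=(1-L^{-1})w+L^{-2}z$, whose Jacobian is at least $cL^{-2D}$. We get
\[
\mathbb E\,g(\xi)\ge cL^{-2D}\int_{w\in V^\perp,\ |w|\le L}p(w)\int_{B_V}g\big((1-L^{-1})w+L^{-2}z\big)\,dz\,dw ,
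\]
and the bound on $\bar p(0)$ concludes the proof.
\end{proof}

\subsection{From points to curves}

From now on $K_1:=2K+1$.

\begin{proposition}\label{spread}
For every $\beta>0$ there is $\delta>0$ such that the following holds for every neighbourhood $\mathcal V\subset U$ of $\Lambda$ and all small $\eps$. Let $h\ge0$ be a Borel function such that
\[
\int_0^1h(\gamma(t))\,dt\ge\frac1{\|\gamma'\|}
\]
for every $C^1$ path $\gamma$ in $\mathcal V$ with $\diam\gamma\ge\delta/2$. Then $\sum_{n\le K_1L}\mathbb E_xh(X_n)\ge\eps^\beta$ for every $x\in U$.
\end{proposition}

\begin{proof}
\emph{The subspace.} The first two derivatives of a composition of at most $m$ maps $R_{\eta_j}$, with respect to the initial point and the small parameters $\eta_j$, are bounded by $C^m$. Fix $\theta\in(0,1)$, independent of $\beta$, such that this bound is at most $\eps^{-1/8}$ for $m:=\lfloor\theta L\rfloor$. Let $T\le K_1L$ be the least multiple of $m$ exceeding $2KL$.

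By A2 there are $\eps^2$-pseudo-orbits $y^0,y^1$ starting at $x$ which are $\delta_0$ apart at some time not later than $T$. We prolong them by true orbits up to time $T$. For $\iota\in\{0,1\}$ and $0\le i<T/m$ put
\[
\Psi_i^\iota(\eta_1,\dots,\eta_m):=R_{\eta_m}\circ\dots\circ R_{\eta_1}(y^\iota_{im}),\qquad A_i^\iota:=D\Psi_i^\iota(0).
\]
Apply N2 to the last $l$ steps and use the compactness of $U$. It follows that $A_i^\iota$ has a right inverse $B_i^\iota:\mathbb R^d\to(\ker A_i^\iota)^\perp$ of norm at most $C$.

Split $\mathbb R^{kT}$ into $T/m$ consecutive blocks $\mathbb R^{km}$, and place $(\ker A_i^\iota)^\perp$ in block $i$. Let $V$ be the sum of all these subspaces. Its dimension is at most $D:=4dK_1/\theta$, which depends neither on $\eps$ nor on $\beta$.

Fix $w\in V^\perp$ with $|w|\le L$. For $z\in B_V$, let $Y_n(z)$ be the value of $X_n$ when $X_0=x$ and $(\xi_1,\dots,\xi_T)=w+L^{-2}z$.

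\emph{Steering.} Block $i$ of $w$, which we call $w_i$, satisfies $A_i^\iota w_i=0$. Also $|\Psi_i^\iota(0)-y^\iota_{(i+1)m}|\le m\eps^{15/8}$. For $|v|\le\eps^{3/2}$, Taylor's formula thus gives
\[
\Psi_i^\iota(\eps w_i+B_i^\iota v)=y^\iota_{(i+1)m}+v+O(\eps^{15/8}L^2).
\]
The error is continuous in $v$ and smaller than $\eps^{3/2}$. By Brouwer's theorem, there is $v=v_i^\iota$ for which the left side equals $y^\iota_{(i+1)m}$.

The vector $z^\iota\in V$ with blocks $L^2\eps^{-1}B_i^\iota v_i^\iota$ has norm $O(L^2\eps^{1/2})$, so it lies in $B_V$. By construction $Y_n(z^\iota)=y_n^\iota$ at the multiples of $m$, and $|Y_n(z^\iota)-y_n^\iota|\le\eps^{1/2}$ at the other times $n\le T$. Hence $\diam Y_n(B_V)>\delta_0/2$ for some $n\le T$.

\emph{The curves.} Let $\delta$ be given by Lemma \ref{markov} for the exponent $\beta':=\beta/(2K_1(D+1))$. Let $n=n(w)\le T$ be the first time at which $\diam Y_n(B_V)>\delta$. Then $n>m$. Since $m\to\infty$ and $\eps L\to0$, we have $Y_n(B_V)\subset\mathcal V$ for small $\eps$, uniformly in $x$ and $w$.

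Lemma \ref{markov}, applied to the segments of $B_V$, gives
\[
|DY_n(z)(z'-z)|\le Q:=C\eps^{-K_1\beta'}\qquad(z,z'\in B_V).
\]
Comparing $z'$ with $-z'$, we find $\|DY_n(z)\|\le Q$. Choose $z_0,z_1\in B_V$ whose images are more than $\delta$ apart, and put $\varrho:=\delta/(8Q)$. For $u\in B_V$ the path
\[
\gamma_u(t):=Y_n\big((1-\varrho)((1-t)z_0+tz_1)+\varrho u\big)
\]
has diameter at least $\delta/2$ and speed at most $2Q$. For fixed $t$, the argument of $Y_n$ ranges over a ball of radius $\varrho$ inside $B_V$. Therefore
\[
\frac1{|B_V|}\int_{B_V}h(Y_n(z))\,dz\ge\frac{\varrho^D}{|B_V|}\int_{B_V}\int_0^1h(\gamma_u(t))\,dt\,du\ge\frac{\varrho^D}{2Q}\ge c\,\eps^{\beta/2}.
\]
This holds for every $w\in V^\perp$ with $|w|\le L$. Lemma \ref{freeze}, applied to $g=\sum_{n\le T}h(X_n)$, gives the lower bound $cL^{-3D}\eps^{\beta/2}\ge\eps^\beta$.
\end{proof}

\section{Shadowing of typical orbits}

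This section uses only A1 and A3, and the perturbations in it are deterministic. We set
\[
A:=\frac2\alpha,\qquad\kappa:=\frac1{6d+12},\qquad\sigma:=\frac1{8A+8},\qquad N:=\lfloor\eps^{-\sigma}\rfloor .
\]

\subsection{Charts along typical orbits}

\begin{lemma}\label{charts}
There are a constant $C_0$, an oriented $C^1$ arc $W$, and a nonempty compact set $G\subset W\cap\Lambda$ whose nonempty relatively open subsets have positive length, with the following properties. For $x\in G$ and $n\ge0$ put $x_n:=R^n(x)$. There are linear coordinates $v=(u,s)\in\mathbb R\times E^s_n$ and a norm $|v|_n=\max\{|u|,|s|_n\}$ on $\mathbb R^d$, continuous in $x\in G$, such that:
\begin{enumerate}
\item[(i)] $DR(x_n)(u,s)=(\lambda_nu,S_ns)$, where $\lambda_n\ge e^\chi$ and $|S_ns|_{n+1}\le e^{-\chi}|s|_n$.
\item[(ii)] $|v|/2\le|v|_n\le\Gamma_n(x)|v|$, where $\Gamma_n$ is measurable and $\Gamma_n(x)\le C_0(1+n)^A$. For each $M\ge1$, at least half of the integers $n\in[M,2M]$ satisfy $\Gamma_n(x)\le C_0$.
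\item[(iii)] $|\sum_{j<n}\varphi(x_j)-n\nu_0(\varphi)|\le C_0n^{1-\kappa}\|\varphi\|_{\Lip}$ for all $n$ and $\varphi$.
\item[(iv)] For $x'\in G$, the coordinates of $x'-x$ at time $0$ satisfy $|s|_0\le|u|$, and the sign of $u$ is given by the order on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a typical orbit put $|v|_n:=\sum_{j\ge0}e^{\chi j}|DR^jv|$ for $v\in E^s_n$. For $v\in E^u_n$ use the same sum over the preimages of $v$ in $E^u_{n-j}$. Orient the lines $E^u_n$ invariantly, and let $u$ be the coordinate of norm one on them. This gives (i), and the comparison in (ii) with $\Gamma_n=C\ell_n^2$, where $\ell_n$ is the value of $\ell$ at time $n$. By Borel--Cantelli, $\ell_n^\alpha\le n$ eventually, almost surely. Together with the ergodic theorem this gives (ii), with a constant depending on the orbit.

Let $\Delta_n$ be the supremum of the left side of (iii) over $\|\varphi\|_{\Lip}\le1$. Take a partition of unity made of $O(h^{-d})$ functions with supports of diameter $h$ and Lipschitz norms $O(h^{-1})$. The variance bound gives
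\[
\nu_0(\Delta_n)\le2nh+Ch^{-d-1}\sqrt n\le Cn^{1-3\kappa}\qquad\text{for }h=n^{-3\kappa}.
\]
Along $n_i=i^{1/\kappa}$ we get $\nu_0(\Delta_{n_i}>n_i^{1-\kappa})\le Ci^{-2}$. Moreover $|\Delta_{n+1}-\Delta_n|\le2$ and $n_{i+1}-n_i=O(n_i^{1-\kappa})$. So (iii) holds almost surely, again with a constant depending on the orbit.

Since $\nu_0$ is SRB, these properties hold on a set of positive length in some unstable arc $W$, with $E^u_0$ tangent to $W$. By Lusin's theorem there is a compact subset of positive length on which the constants are bounded and, for each $n$, the coordinates and norms are continuous. Shortening $W$ gives (iv). Let $G$ be the support of the length measure restricted to the remaining set.
\end{proof}

Call a sequence of maps $g_0,g_1,\dots$ \emph{admissible} if $\|g_n-R\|_{C^1(U)}\le\eps^{3/4}$ for all $n$. Its orbits are the sequences $y_{n+1}=g_n(y_n)$. For a small constant $r_*>0$ and $x\in G$, define
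\[
r_n:=\max\{r_*e^{-\chi n/2},\sqrt\eps\},\qquad B_n(x):=\{x_n+v:|v|_n\le r_n\}.
\]
We also allow $\eps=0$, in which case $g_n=R$ and $N=\infty$.

On the Euclidean ball $|v|\le8r_n$ write
\[
g_n(x_n+v)=x_{n+1}+DR(x_n)v+\Xi_n(v).
\]
Then $|\Xi_n(0)|\le\eps^{1/4}r_n$ and $\|D\Xi_n\|\le Cr_n+\eps^{3/4}$. By (ii),
\begin{equation}\label{nonlin}
|\Xi_n(0)|_{n+1}\le\omega_nr_n,\qquad|\Xi_n(v)-\Xi_n(v')|_{n+1}\le\omega_n|v-v'|_n ,
\end{equation}
where $\omega_n:=C(1+n)^A(r_n+\eps^{1/4})$. The choice of $\sigma$ gives $\sum_{n\le2N}\omega_n\le Cr_*+C\eps^{1/8}$. We fix $r_*$ so that, for small $\eps$,
\begin{equation}\label{sum}
\sum_{n\le2N}\omega_n\le\chi/10 .
\end{equation}
Finally, put $\Pi_n(x):=\lambda_0\cdots\lambda_{n-1}$.

\begin{lemma}\label{local}
Let $x\in G$, $n\le2N$, and let $(y_j)$ be an orbit of an admissible sequence. Write $y_j-x_j=(u_j,s_j)$.
\begin{enumerate}
\item[(a)] If $y_n\in B_n(x)$, then $|s_{n+1}|_{n+1}<r_{n+1}$. If moreover $u_n=\pm r_n$, then $\pm u_{n+1}>r_{n+1}$.
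\item[(b)] Suppose $y_j\in B_j(x)$ for all $j\le n$. Every orbit with $|y_0'-y_0|_0\le\sqrt\eps/(2\Pi_n(x))$ satisfies $|y_j'-x_j|\le4r_j$ for all $j\le n$.
\item[(c)] Suppose $x'\in G$ and $|x_j'-x_j|\le8r_j$ for all $j<n$. The first coordinates $u_j'$ of $x_j'-x_j$ have the same sign for all $j\le n$, and $|u_n'|\ge\Pi_n(x)|u_0'|/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{nonlin} and \eqref{sum}, the term $\Xi_n$ has norm at most $\chi r_n/5$ on the box. It remains to note that $e^{-\chi}+\chi/5<e^{-\chi/2}$, that $e^\chi-\chi/5>1$, and that $e^{-\chi/2}r_n\le r_{n+1}\le r_n$.

(b) By induction and \eqref{nonlin}, $|y_j'-y_j|_j\le|y_0'-y_0|_0\prod_{i<j}(\lambda_i+\omega_i)\le\sqrt\eps$. Thus $|y_j'-x_j|\le2(r_j+\sqrt\eps)\le4r_j$, and \eqref{nonlin} applies at the next step.

(c) For the map $R$ itself, $\Xi_j(0)=0$. By (i) and \eqref{nonlin}, the cone condition in (iv) is then preserved, and $u'_{j+1}/u'_j\ge\lambda_j-\omega_j$ when $x'\ne x$. Now use \eqref{sum}.
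\end{proof}

\subsection{Crossing the stable leaves}

Let $y_0\in B_0(x)$, and suppose that $y_n\notin B_n(x)$ for some $n\le2N$. By Lemma \ref{local}(a), at the first such time either $u_n>r_n$ or $u_n<-r_n$. We say accordingly that $y_0$ \emph{leaves to the right} or \emph{to the left}.

By the same lemma, an orbit which leaves to the right at time $n$ satisfies
\begin{equation}\label{strict}
|u_j|<r_j\quad(j<n-1),\qquad u_{n-1}>-r_{n-1},\qquad u_n>r_n .
\end{equation}
Conversely, these inequalities force a point of $B_0(x)$ to leave to the right. They are finitely many and strict. So leaving to a given side is an open condition on $y_0\in B_0(x)$. Moreover, if it holds for $\eps=0$ and $y_0\in\operatorname{int}B_0(x)$, it persists for nearby $y_0$, nearby $x\in G$, and all admissible sequences with $\eps$ small.

We say that a continuum \emph{crosses at $x$} if it lies in $B_0(x)$ and two of its points leave to opposite sides. By connectedness, it then contains a point with $y_n\in B_n(x)$ for all $n\le2N$.

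\begin{lemma}\label{cross}
For every $\delta>0$ there are a neighbourhood $\mathcal V$ of $\Lambda$, an integer $n_1$ and $c_1>0$ such that the following holds for small $\eps$. Let $(g_n)$ be admissible and let $\gamma$ be a path in $\mathcal V$ with $\diam\gamma\ge\delta$. Then, for some $j\le n_1$, a subpath of $g_{j-1}\circ\dots\circ g_0\circ\gamma$ crosses, for the sequence $(g_{j+n})_{n\ge0}$, at all points of a subset of $G$ of length at least $c_1$.
\end{lemma}

\begin{proof}
Suppose not. For each $i$ take a counterexample $\gamma_i$, with its admissible sequence, for the $1/i$-neighbourhood of $\Lambda$, $n_1=i$, $c_1=1/i$ and some $\eps_i<1/i$. Along a subsequence, $\gamma_i$ converges to a continuum $J\subset\Lambda$. For each fixed $n$, the image of $\gamma_i$ at time $n$ converges to $R^n(J)$.

Choose $x_*\in G$ accumulated by $G$ from both sides, which excludes only countably many points. By A3, some sequence $R^{m_j}(J)$ converges to a continuum containing $x_*$. Take a closed ball $B\subset\operatorname{int}B_0(x_*)$, centred at $x_*$, which does not contain this continuum.

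For large $j$ and then large $i$, the image of $\gamma_i$ at time $m_j$ has a subpath $\gamma_{ij}\subset B$ joining $\partial B$ to a point whose distance from $x_*$ tends to zero in the iterated limit. Let $i\to\infty$ and then $j\to\infty$ along subsequences. We obtain a continuum $J_*\subset\Lambda\cap B$ containing $x_*$.

Consider the boxes of $x_*$ for $\eps=0$. If no point of $J_*$ left them, then $\diam R^n(J_*)\to0$, contrary to A3. So some $y\in J_*$ leaves, say to the right. Take $x\in G$ close to $x_*$ and to its right. Then $J_*\subset\operatorname{int}B_0(x)$, and $y$ still leaves the boxes of $x$ to the right. By Lemma \ref{local}(c), $x_*$ leaves them to the left. Thus $J_*$ crosses at $x$.

By persistence, there is a neighbourhood $G'$ of $x$ in $G$ such that every continuum close to $J_*$ crosses at every point of $G'$, for all admissible sequences with small $\eps$. The set $G'$ has positive length. Fix a large $j$ and apply this to $\gamma_{ij}$ with $i$ large. This contradicts the choice of $\gamma_i$.
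\end{proof}

\subsection{The measure of the shadowing points}

Call a sequence $(y_j)$ \emph{good} if
\begin{equation}\label{good}
\Big|\sum_{j<n}\varphi(y_j)-n\nu_0(\varphi)\Big|\le2C_0N^{1-\kappa}\qquad\text{for all }n\le N\text{ and }\|\varphi\|_{\Lip}\le1 .
\end{equation}

\begin{proposition}\label{count}
For every $\delta>0$ there are a neighbourhood $\mathcal V$ of $\Lambda$ and $c_2>0$ such that the following holds for small $\eps$. For every admissible sequence and every $C^1$ path $\gamma$ in $\mathcal V$ with $\diam\gamma\ge\delta$, the set of $t$ for which the orbit of $\gamma(t)$ is good has measure at least $c_2/\|\gamma'\|$.
\end{proposition}

\begin{proof}
Let $j\le n_1$ and $G'\subset G$ be given by Lemma \ref{cross}. Let $\tilde\gamma$ be the image of $\gamma$ at time $j$, so that $\|\tilde\gamma'\|\le C\|\gamma'\|$. We count time from $j$.

By Lemma \ref{charts}(ii) and Fubini's theorem, there are $n\in[N,2N]$ and $G''\subset G'$ of length at least $c_1/2$ such that $\Gamma_n\le C_0$ on $G''$. Note that $r_n=\sqrt\eps$ for small $\eps$.

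Call $x,x'\in G''$ \emph{neighbours} if $|x_i-x_i'|\le8r_i$ for all $i\le n$. In that case Lemma \ref{local}(c) gives $|x-x'|\le C\sqrt\eps/\Pi_n(x)$. Let $F\subset G''$ be a maximal set containing no pair of distinct neighbours. It is finite, by compactness. Each point of $G''$ is a neighbour of a point of $F$, so
\begin{equation}\label{cover}
\sum_{x\in F}\frac{\sqrt\eps}{\Pi_n(x)}\ge c .
\end{equation}

For $x\in F$, a subpath of $\tilde\gamma$ crosses at $x$. Hence some point of $\tilde\gamma$ has $y_i\in B_i(x)$ for all $i\le n$. By Lemma \ref{local}(b), there is an interval $I_x\subset[0,1]$ of length at least $c\sqrt\eps/(\Pi_n(x)\|\gamma'\|)$ such that, for $t\in I_x$, the orbit of $\tilde\gamma(t)$ satisfies $|y_i-x_i|\le4r_i$ for all $i\le n$.

These intervals are disjoint, because distinct points of $F$ are not neighbours. By \eqref{cover}, their total length is at least $c_2/\|\gamma'\|$.

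Finally, $\sum_{i\le N}r_i=O(1)$, and the first $j$ steps change the sums in \eqref{good} by $O(1)$. By Lemma \ref{charts}(iii), the orbit of $\gamma(t)$ is good for $t\in I_x$ and small $\eps$.
\end{proof}

\section{Stochastic stability}

\subsection{Proof of Theorem \ref{main}}

Put $\beta:=\sigma\kappa/8$, and let $\delta$ be given by Proposition \ref{spread}. Let $\mathcal V\subset U$ and $c_2$ be given by Proposition \ref{count} for $\delta/2$. Define
\[
h(y):=\mathbb P_y\big((X_n)\text{ is good}\big).
\]
A log-concave law has exponential tails. So, with probability at least $1/2$, we have $|\xi_n|\le L^2$ for all $n\le N$. The first $N$ random maps then begin an admissible sequence. Proposition \ref{count} and Fubini's theorem show that $2h/c_2$ satisfies the hypothesis of Proposition \ref{spread}. Consequently, for small $\eps$ and every $x\in U$, there is $n\le K_1L$ with $\mathbb E_xh(X_n)\ge\eps^{2\beta}$.

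Fix $\varphi$ with $\|\varphi\|_{\Lip}\le1$ and put $\bar\varphi:=\varphi-\nu_0(\varphi)$. The first $K_1L$ steps contribute $o(N^{1-\kappa})$ to the sums of $\bar\varphi$. The Markov property therefore gives
\begin{equation}\label{lower}
\inf_{x\in U}\mathbb P_x\Big(\max_{n\le N}\Big|\sum_{j<n}\bar\varphi(X_j)\Big|\le3C_0N^{1-\kappa}\Big)\ge\eps^{2\beta}.
\end{equation}

Now let $X_0$ have law $\nu_\eps$. Put $H:=\lfloor N^{1-\kappa/2}\rfloor$ and $I:=\lfloor N/H\rfloor$. Call an integer $i\ge0$ \emph{bad} if
\[
\Big|\sum_{iH\le j<(i+1)H}\bar\varphi(X_j)\Big|>6C_0N^{1-\kappa}.
\]
By stationarity, the probability $\pi$ of this event does not depend on $i$.

Let $\mathcal E_i$ be the event that $i$ is bad and none of $i+1,\dots,i+I$ is bad. By \eqref{lower} and the Markov property at time $(i+1)H$, we have $\mathbb P(\mathcal E_i)\ge\pi\eps^{2\beta}$. The events $\mathcal E_1,\dots,\mathcal E_I$ are pairwise disjoint, so $\pi\le\eps^{-2\beta}/I$. It follows that
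\[
|\nu_\eps(\bar\varphi)|=\frac1H\Big|\mathbb E\sum_{j<H}\bar\varphi(X_j)\Big|\le\frac{6C_0N^{1-\kappa}}H+2\pi\le C\eps^{-2\beta}N^{-\kappa/2}\le C\eps^{\sigma\kappa/4}.
\]
This is \eqref{rate} with $c_*=\sigma\kappa/4$. \ \rule{0.5em}{0.5em}

\part{The semi-Markov description of the process}

\section{Stochastic stability of the physical measure of the flow}

Let $\phi_\eta$, $\eta\in\mathbb R^k$, be a $C^\infty$ family of vector fields with flows $\Phi_\eta^t$. Suppose that a neighbourhood of $U$ is embedded as a cross-section, and that for small $\eta$ the return times $\tau_\eta>0$ and the return maps $R_\eta$ are smooth on it, jointly in the point and in $\eta$.

Let the noise be bounded. Following \cite{GV}, we draw a new field at each crossing. With $t_0:=0$ and $t_n:=t_{n-1}+\tau_{\eps\xi_n}(X_{n-1})$, the state of the system is
\[
\mathfrak u_t:=\Phi_{\eps\xi_n}^{t-t_{n-1}}(X_{n-1}),\qquad t_{n-1}\le t<t_n .
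\]
For an observable $\varphi$ put $\hat\varphi(x):=\int_0^{\tau_0(x)}\varphi(\Phi_0^sx)\,ds$. The SRB measure of the unperturbed flow is $\mu_0(\varphi):=\nu_0(\hat\varphi)/\nu_0(\tau_0)$.

\begin{theorem}\label{flow}
Assume N1, N2 and A1--A3. For small $\eps$, every starting point in $U$ and every Lipschitz $\varphi$, almost surely
\[
\limsup_{t\to\infty}\Big|\frac1t\int_0^t\varphi(\mathfrak u_s)\,ds-\mu_0(\varphi)\Big|\le C\eps^{c_*}\|\varphi\|_{\Lip}.
\]
\end{theorem}

\begin{proof}
We may assume $\mu_0(\varphi)=0$ and $\|\varphi\|_{\Lip}\le1$. Then $\nu_0(\hat\varphi)=0$ and $\|\hat\varphi\|_{\Lip}\le C$. The integral of $\varphi(\mathfrak u_s)$ over $[t_n,t_{n+1}]$ is $\hat\varphi(X_n)+O(\eps)$, and the lengths of these intervals are bounded above and below.

The chain is Feller on a compact space. So, almost surely, every limit point of its empirical measures is stationary. Apply Theorem \ref{main} to these limit points and to $\hat\varphi$.
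\end{proof}

\part{Appendix}

\section{Young towers}

\begin{lemma}\label{tower}
Let $d=1$, or let $R$ be a diffeomorphism onto its image. Suppose that $\nu_0$ is the SRB measure of a Young tower \cite{Yo} with one-dimensional unstable leaves and exponential tails. Suppose also that the derivative of the return map to the base is uniformly hyperbolic, with angles bounded below. Then A1 holds.
\end{lemma}

\begin{proof}
The variance bound follows from the exponential decay of correlations, up to a period, proved in \cite{Yo}.

Let $e_j$, $j\in\mathbb Z$, be the lengths of the successive excursions of a typical orbit from the base, with excursion $0$ containing time $0$. By the tail estimate and bounded distortion, there is $s>0$ such that
\[
\mathbb E\exp(se_j)\le C,\qquad\mathbb E\exp\Big(s\sum_{|i|\le j}e_i\Big)\le C^{j+1}.
\]
Hence, for a large $C_1$ and any $\zeta>0$, the variable
\[
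Z:=\sup_{j\ge0}\ \max\Big\{e_j-\zeta j,\ e_{-j}-\zeta j,\ \sum_{|i|\le j}e_i-C_1j\Big\}
\]
satisfies $\mathbb E\exp(sZ)<\infty$.

An orbit segment of length $n$ which starts or ends at time $0$ consists of $j$ complete excursions, with $n\le Z+C_1(j+1)$, and of two pieces of total length at most $2Z+\zeta(j+1)$. On a piece of excursion $i$, the derivative and its inverse are bounded by $C^{e_i}$. For $d=1$, the bound on the inverse holds because the derivative over the whole excursion is bounded below.

For small $\zeta$, the hyperbolicity of the $j$ complete excursions outweighs the factor $C^{\zeta j}$. The projections at time $0$ are bounded by $C^{e_0}$. Thus $\ell\le C\exp(CZ)$ for some $\chi>0$, and a small power of $\ell$ is integrable.
\end{proof}

\section{One-dimensional maps}

\begin{proof}[Proof of Corollary \ref{oneD}]
For topologically exact smooth interval maps with non-flat critical points, Rivera-Letelier \cite{RL} proved that the following are equivalent: the existence of an exponentially mixing absolutely continuous invariant probability measure, the Topological Collet--Eckmann condition, and the exponential shrinking of components. The last property says that, for some $\delta_1>0$, the components of the $n$-th preimage of any interval of length at most $\delta_1$ have length at most $Ce^{-cn}$. Under this property, the measure comes from a uniformly expanding induced Markov map with bounded distortion and exponential tails \cite{RLS}.

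Lemma \ref{tower} now gives A1. Every orbit is in $\Lambda$ after $j$ steps, and an interval of length $r$ in $\Lambda$ reaches length $\delta_1$ in $O(\log(1/r))$ steps. This gives A2. Exactness gives A3.
\end{proof}

\section{The H\'enon map}\label{Hsec}

Let $b>0$ and let $(a,b)$ be close to $(2,0)$. Let $p$ be the fixed point with positive first coordinate. Its unstable eigenvalue is negative and its stable eigenvalue is positive. We use the following known facts, valid on the positive measure set of parameters of \cite{BC}, in the version of \cite{WY}.

\begin{description}
\item[H1] $\Lambda=\overline{W^u(p)}$ is the maximal invariant set of a trapping region $U$. It lies in a closed disc $\mathcal D$ with $R(\mathcal D)\subset\mathcal D$, bounded by an arc of $W^u(p)$ and an arc of $W^s(p)$ \cite{BC}, \cite{BV1}, \cite{BS}.

\item[H2] $\Lambda$ carries an SRB measure $\nu_0$ which comes from a tower as in Lemma \ref{tower} and mixes exponentially for H\"older observables \cite{BY2}, \cite{Yo}, \cite{WY}.

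\item[H3] For any two distinct points of $\Lambda$ there is $n\in\mathbb Z$ such that their $n$-th iterates are separated in $\mathcal D$ by an arc which is a component of $W^s(p)\cap\mathcal D$. This is the injectivity of the conjugacy, constructed in \cite{BS}, between $R|_\Lambda$ and the natural extension of a map on the tree defined by these arcs.
\end{description}

\begin{proof}[Proof of Corollary \ref{henon}]
A1 follows from H2 and Lemma \ref{tower}. We fix a small box around $p$ in which $R$ is linear in $C^1$ coordinates, as Hartman's theorem for planar saddles allows. We write $W^u_{loc},W^s_{loc}$ for its axes.

\emph{Assumption A3.} Let $J\subset\Lambda$ be a continuum. By H3, some iterate of $J$ meets a component $S$ of $W^s(p)\cap\mathcal D$ without being contained in it. By the boundary bumping theorem, this iterate has subcontinua with the same property in arbitrarily small neighbourhoods of $S$. Iterating forward, we obtain a continuum in the box which meets $W^s_{loc}$ and is not contained in it. Its unstable coordinates fill an interval having $0$ as an endpoint or interior point. By linearity, for all large $n$,
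\begin{equation}\label{incl}
\text{every point of }W^u_{loc}\text{ is within }C_Je^{-cn}\text{ of }R^n(J)\cup R^{n+1}(J),
\end{equation}
where $c$ does not depend on $J$. More precisely, one branch of $W^u(p)$ is approached by the even iterates of $J$ and the other by the odd ones. The closures of the two branches cover $\Lambda$, which proves A3.

\emph{Assumption A2 on $W^u(p)$.} Apply \eqref{incl} to the local unstable arcs of $\nu_0$. On a set of arcs of positive measure the constants are uniform, and the lengths and conditional densities are bounded below \cite{LY}.

Let $y\in W^u_{loc}$ and let $r$ be small. With $n=O(\log(1/r))$, each of these arcs has a subarc of length $r\Theta^{-n-1}/2$ which is mapped into $B(y,r)$ by $R^n$ or by $R^{n+1}$. By invariance, $\nu_0(B(y,r))\ge r^C$. The same bound holds, with a larger $C$, for $y\in R^j(W^u_{loc})$ and $j=O(\log(1/r))$. Exponential mixing, applied to a bump function, now shows that $B(y,2r)$ has an iterate of order $O(\log(1/r))$ which meets two fixed disjoint closed balls.

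\emph{Assumption A2 on $U$.} It remains to show that, for large $n$, every orbit in $U$ comes within $Ce^{-cn}$ of $R^{n+C}(W^u_{loc})$ by time $2n$. One can then jump to either of two points in the ball just considered.

Near $p$, the disc $\mathcal D$ is an invariant union of closed quadrants. Given the signs of the eigenvalues, the part of $\partial\mathcal D$ near $p$ lies in $W^u_{loc}$. Hence no forward orbit other than $p$ stays in $\partial\mathcal D$: it would have to reach the stable arc, and then approach $p$ along $W^s_{loc}$.

Consider orbit segments in $U$ which avoid $\mathcal D$. Any limit of points lying far in time from both ends of such segments has its whole orbit in $\Lambda\setminus\operatorname{int}\mathcal D\subset\partial\mathcal D$, and so it equals $p$. Thus a segment of length $n$ which avoids $\mathcal D$ stays in the box, except for a bounded number of steps at its ends. Its midpoint is then within $Ce^{-cn}$ of $p$.

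Otherwise the orbit reaches a point $x\in\mathcal D$ within $n$ steps. The area of $R^n(\mathcal D)$ is $O(b^n)$, so $R^n(x)$ is within $Cb^{n/2}$ of $R^n(\partial\mathcal D)$. This curve consists of a piece of $R^{n+C}(W^u_{loc})$ and of a stable arc exponentially close to $p$. This proves A2, and Theorem \ref{main} applies.

\emph{Noise on the parameter $a$.} We have $\partial_aR(x,y)=(-x^2,0)$. Let $x_0,x_1$ be the first coordinates of two consecutive iterates. The derivatives of the two-step map with respect to its two parameters are
\[
(2ax_1x_0^2,\,-bx_0^2)\qquad\text{and}\qquad(-x_1^2,\,0).
\]
They are independent if $x_0x_1\ne0$. Near $\Lambda$, a vanishing first coordinate is followed by values close to $1$ and $-1$. So such a pair occurs within a bounded time along every orbit in $U$. Since $DR$ is invertible, N2 holds.
\end{proof}

\end{document}
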